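# Stripes are the ground states of Ising ferromagnets with dipolar, Coulomb or Yukawa repulsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the stripe conjecture for the two-dimensional dipolar Ising model: for every sufficiently large ferromagnetic coupling, the ground states are exactly the periodic stripes of optimal width. The same holds on $\mathbb Z^d$, for every $d\ge2$ and every positive mixture of Yukawa repulsions, as soon as the optimal width exceeds a constant depending only on $d$. This covers all power laws $|x|^{-p}$ with $p>0$ and $p\ge d-2$. We also show that stripes of any width minimise all these repulsive energies simultaneously among configurations with no larger perimeter.

## 1. Introduction

### 1.1 The problem and previous results

Place particles on a toric grid, and write $\sigma_x=1$ for occupied sites and $\sigma_x=-1$ for empty ones. Call a bond with unequal spins a *wall*. We study the Hamiltonian

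$$H(\sigma)=J\sum_{\text{bonds }\{x,y\}}(1-\sigma_x\sigma_y)+\frac12\sum_{x\ne y}K(x-y)\sigma_x\sigma_y ,$$

where $K>0$ is a repulsion, summed over periodic images, and each wall costs $2J$.

For $J=0$ one expects a checkerboard. Bouman, Draisma and van Leeuwaarden [2] proved this in many cases at half filling, for repulsions depending on the Lee distance. Zhang [15] recently proved their Checkerboard Conjecture for all completely monotone potentials. For the dipolar kernel the checkerboard goes back to [7]. The method of [2] bounds the energy by the least Fourier eigenvalue, and it succeeds because the checkerboard is a single Fourier mode. Its authors asked for a stronger relaxation that certifies other patterns, and for results on Euclidean distances.

A central open case beyond the checkerboard is the dipolar model, with $d=2$ and $K(z)=|z|^{-3}$. Here the two terms of $H$ compete, and for large $J$ the ground states are conjectured to be periodic stripes. The prediction comes from [13], and its rigorous study began with Giuliani, Lebowitz and Lieb [8]. Fermi and Giuliani [6] state it as follows.

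> **Stripe conjecture.** There is $J_0$ such that, for all $J\ge J_0$, on every square torus whose side is a multiple of twice the optimal stripe width, the only minimisers are the stripes of optimal width.

The best previous results known to us are these.

* For the dipolar model, stripes are optimal among one-dimensional configurations [8, 9], and among configurations whose domain boundaries are complete straight lines [6]. For general configurations, the lower bound of [8] has the right order but not the right constant.
* For $K=|z|^{-p}$ with $p>2d$ and $J$ just below the ferromagnetic threshold $J_c$, Giuliani and Seiringer [11] proved that stripes are exact ground states, following [10]. Daneri and Runa [4] reached $p\ge d+2$. Kerschbaum [12] reached $p\ge d+2-\epsilon$ in a continuum model. The dipolar exponent is $p=d+1$.
* In the continuum, with Euclidean perimeter, Reggiani [14] recently proved that lamellae minimise the Ohta–Kawasaki and Yukawa energies for $2\le d\le7$.

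We prove the stripe conjecture, and its analogue in every dimension for all exponents down to the Coulomb exponent.

### 1.2 Setting

Fix $d\ge2$. For $M\ge0$ let

$$Y_M(z)=\int_0^\infty(4\pi r)^{-d/2}e^{-|z|^2/(4r)-M^2r}\,dr$$

be the Yukawa potential, that is, the Green function of $-\Delta+M^2$ on $\mathbb R^d$. Call $K$ **admissible** if it is finite on $\mathbb Z^d\setminus\{0\}$ and $K=\int Y_M\,d\nu(M)$ for a nonzero positive measure $\nu$ on $[0,\infty)$.

The kernel $|z|^{-p}$ is admissible whenever $p>0$ and $p\ge d-2$. Take $d\nu$ proportional to $M^{p-d+1}dM$ if $p>d-2$, and a point mass at $0$ if $p=d-2$.

An admissible kernel has the form $K(z)=\int e^{-|z|^2/(4r)}d\gamma(r)$, where $d\gamma=(4\pi r)^{-d/2}\big(\int e^{-M^2r}d\nu\big)dr$. Its symbol on $\mathbb T^d=(-\pi,\pi]^d$ is

$$\hat K(k)=\int\Big(\prod_{i=1}^d\Theta_r(k_i)-1\Big)d\gamma(r),\qquad \Theta_r(\theta)=\sum_{n\in\mathbb Z}e^{-n^2/(4r)}e^{in\theta}.$$

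For $k\neq0$ the integrand is $O_k(e^{-1/(4r)})$, by Poisson summation when $r\ge 1$, so the integral converges. If $K$ is summable, then $\hat K(k)=\sum_{z\ne0}K(z)e^{ik\cdot z}$. Otherwise $\hat K$ is the usual Ewald sum and $\hat K(0)=+\infty$.

A **state** is a translation-invariant probability measure $P$ on $\{\pm1\}^{\mathbb Z^d}$, with expectation $\langle\cdot\rangle$. Its spectral measure is the probability measure $\mu$ on $\mathbb T^d$ with $\langle\sigma_0\sigma_z\rangle=\int e^{ik\cdot z}d\mu$. Define

$$\rho_i=P(\sigma_0\ne\sigma_{e_i}),\qquad \rho=\sum_i\rho_i,\qquad E(P)=\int\hat K\,d\mu,\qquad \mathcal E_J(P)=2J\rho+\tfrac12E(P).$$

Thus $\rho$ is the perimeter per site. A **ground state** is a state minimising $\mathcal E_J$.

A configuration on any toric grid defines a state by periodic extension and uniform random translation, and $\mathcal E_J$ is then its energy per site. If $K$ is not summable, this energy is finite exactly when half the sites are occupied.

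An **$h$-stripe** is a translate of $\sigma_x=(-1)^{\lfloor x_i/h\rfloor}$ for some $i$. Write $E_h$ for its repulsive energy and $\mathcal E_J(h)=2J/h+E_h/2$ for its total energy. Put $J_h=\frac14h(h+1)(E_{h+1}-E_h)$ for $h\ge1$, so that

$$\mathcal E_J(h+1)-\mathcal E_J(h)=\frac{2(J_h-J)}{h(h+1)}.\tag{1}$$

### 1.3 Results

**Theorem 1.** *For each $d\ge2$ there is an integer $h_0=h_0(d)$ such that the following hold for every admissible $K$.*

(a) *The sequence $(J_h)_{h\ge h_0}$ increases strictly to $J_c:=\sum_{z:\,z_1>0}z_1K(z)\in(0,\infty]$.*

(b) *If $h>h_0$ and $J_{h-1}<J<J_h$, the ground states are exactly the states concentrated on $h$-stripes.*

(c) *If $h\ge h_0$ and $J=J_h$, the ground states are exactly the states concentrated on $h$-stripes and $(h+1)$-stripes.*

(d) *If $K$ is summable, $h>h_0$ and $J_{h-1}\le J\le J_h$, then flipping any nonempty finite set of spins in an $h$-stripe strictly increases $H$.*

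In particular, in cases (b) and (c), on any toric grid on which an optimal stripe fits, the minimisers are exactly the optimal stripes that fit.

For $K=|z|^{-p}$ we have $J_c=\infty$ precisely when $p\le d+1$. This gives the following.

**Corollary.** *The stripe conjecture is true. So is its analogue for the Coulomb repulsion $1/|z|$ at half filling in dimensions two and three.*

The second theorem needs no large parameter. It is a universal optimality statement in the spirit of [3].

**Theorem 2.** *Let $d\ge2$ and $h\ge1$, and let $K$ be admissible. Every state with $\rho\le1/h$ satisfies $E(P)\ge E_h$. If $h\ge3$, equality holds only for states concentrated on $h$-stripes, and these are the only ground states for all $J$ in some nonempty open interval.*

We do not compute $h_0$, and we do not determine the whole phase diagram for $J<J_{h_0}$.

### 1.4 Method

We first bound $\hat K$ from below on the coordinate axes by a trigonometric polynomial whose energy is controlled by counting walls. This polynomial, built from $W_h$ below, is the lattice version of the one-dimensional comparison kernel in [14]. On the lattice such a bound is sharp for only one value of $J$ per integer width. To cover all $J$ we need a bound that is sharp for two widths at once, and this requires two further steps.

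1. We extend the polynomial off the axes as a *sum* of functions of one coordinate. This works in every dimension and leaves a surplus that measures how far a state is from being one-dimensional (Section 4).
2. We interpolate a second time, at the frequencies of $(h+1)$-stripes. This produces squares of linear statistics that are integers on one-dimensional configurations, so that $N^2\ge|N|$ applies. In general the statistics are not integers, but the rounding error is only $O(1/h)$ times the surplus (Section 5).

Using integrality to strengthen a spectral bound is the idea behind hypermetric inequalities [5], and it also appears in [15]. Theta function products were used for the checkerboard in [1].

**Notation.** Positive constants $c,C$ depend only on $d$. We write

$$t=1-\cos\theta,\qquad t_i=1-\cos k_i,\qquad T=\sum_it_i,\qquad t_{\max}=\max_it_i .$$

The variables $a,m\ge0$ are always related by $a=\cosh m-1$, and formulas at $a=0$ are read as limits.

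For summable $g$ put $\hat g(k)=\sum_zg(z)e^{ik\cdot z}$. Then

$$\Big\langle\Big|\sum_zg(z)\sigma_z\Big|^2\Big\rangle=\int|\hat g|^2d\mu.\tag{2}$$

Unequal spins on a line are separated by a wall, so

$$\int(1-\cos nk_i)\,d\mu=2P(\sigma_0\ne\sigma_{ne_i})\le2|n|\rho_i.\tag{3}$$

Equality holds if and only if, almost surely, any $|n|$ consecutive bonds in direction $i$ contain at most one wall. In particular $\int T\,d\mu=2\rho$.

## 2. Two properties of the symbol

Define $F$ on $[0,2]$ by $F(1-\cos\theta)=\hat K(\theta e_i)$. This does not depend on $i$, and it is finite on $(0,2]$.

**Lemma 1.** *There is a nonzero positive measure $\lambda$ on $[0,\infty)$ with $\int(1+a)^{-2}d\lambda<\infty$ such that*

$$F(t)=F(1)+\int\Big(\frac1{a+t}-\frac1{a+1}\Big)d\lambda(a).\tag{4}$$

*Moreover, for all $k\in\mathbb T^d$ and $0<\tau\le2$,*

$$\hat K(k)\ge F(\tau)+F'(\tau)(T-\tau).\tag{5}$$

*Proof.* With $q=e^{-1/(4r)}$, the Jacobi triple product gives $\Theta_r(\theta)=\Theta_r(0)\vartheta(t)$, where

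$$\vartheta(t)=\prod_{j\ge1}(1-y_jt),\qquad y_j=\frac{2q^{2j-1}}{(1+q^{2j-1})^2}\in(0,\tfrac12).$$

Hence $\vartheta$ is positive, decreasing and convex on $[0,2]$. Also $\ell=\log\vartheta$ is concave, with $\ell(0)=0$.

The integrand in

$$F(t)-F(1)=\int\Theta_r(0)^{d-1}\big(\Theta_r(\theta)-\Theta_r(\pi/2)\big)\,d\gamma(r)$$

therefore has constant sign, so Tonelli's theorem applies. Insert the Poisson formula $\Theta_r(\theta)=\sqrt{4\pi r}\sum_je^{-r(\theta+2\pi j)^2}$, integrate in $r$, and use

$$\sum_{j\in\mathbb Z}\frac1{m^2+(\theta+2\pi j)^2}=\frac{\sinh m}{2m}\cdot\frac1{a+t}.$$

This gives (4). The measure $\lambda$ is obtained by placing mass $\sinh m/(2m)$ at $a=\cosh m-1$, where $m^2=M^2+4\pi^2|n|^2$, summing over $n\in\mathbb Z^{d-1}$, and integrating against $d\nu(M)$. Finiteness of $F(2)$ gives the integrability condition.

For (5), extend $\vartheta$ beyond $2$ by its tangent line, obtaining a convex function $\bar\vartheta$. We claim that $\prod_i\vartheta(t_i)\ge\bar\vartheta(T)$. If $T\le2$, this is subadditivity of $\ell$. If $T>2$, concavity gives

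$$\sum_i\ell(t_i)\ge T\ell(2)/2\ge\ell(2)+(T-2)\ell'(2),$$

and the claim follows from $e^x\ge1+x$. By convexity,

$$\prod_i\vartheta(t_i)\ge\vartheta(\tau)+\vartheta'(\tau)(T-\tau).$$

Multiply by $\Theta_r(0)^d$, subtract $1$, and integrate against $\gamma$. Differentiation under the integral is justified by monotone convergence of the left difference quotients. ∎

## 3. A one-dimensional identity

From now on fix $h\ge3$. For $n\ge1$ consider the Fejér polynomial

$$f_n(t)=\frac{1-\cos n\theta}{1-\cos\theta}=\sum_{x\in\mathbb Z}(n-|x|)_+e^{ix\theta}=n^2\prod_{j=1}^{n-1}\Big(1-\frac t{x_{n,j}}\Big).\tag{6}$$

Its roots are $x_{n,j}=2\sin^2(\pi j/n)$, and $\sum_j1/x_{n,j}=(n^2-1)/6$.

For each $a\ge0$ define

$$\delta_h=\frac1{1+\cosh mh},\qquad w_h(n)=\delta_h\frac{\sinh\big(m(h-|n|)_+\big)}{\sinh m},\qquad W_h(t)=\sum_{n\in\mathbb Z}w_h(n)e^{in\theta}.$$

Comparing Fourier coefficients shows that $(a+t)W_h(t)=\delta_h(\cosh mh-\cos h\theta)$. Equivalently,

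$$\frac1{a+t}=W_h(t)+\frac{\delta_h(1+\cos h\theta)}{a+t}.$$

Apply the same identity, with $h+1$ in place of $h$, to the last term:

$$\frac1{a+t}=W_h+\delta_h(1+\cos h\theta)W_{h+1}+\delta_h\delta_{h+1}\frac{(1+\cos h\theta)(1+\cos(h+1)\theta)}{a+t}.\tag{7}$$

We rewrite the first two terms. For the first,

$$W_h(t)=W_h(0)-t\,v_a(t),\qquad v_a(t)=2\sum_{n=1}^{h-1}w_h(n)f_n(t).$$

For the second, the sequence $w_{h+1}(n)$ is convex on $n\ge0$. Hence $W_{h+1}=\sum_{L=1}^{h+1}\beta_Lf_L$, where

$$\beta_L=w_{h+1}(L-1)-2w_{h+1}(L)+w_{h+1}(L+1)\ge0,\qquad \beta_{h+1}>0.$$

By the mean value theorem, $\sum_L\beta_L=w_{h+1}(0)-w_{h+1}(1)\le1$.

For $1\le L\le h+1$ define a function $\varphi_L$ on $\mathbb Z$ and a polynomial $Q_L$ by

$$\varphi_L=\frac12\sum_{j=0}^{L-1}\big(\mathbf 1_{\{-j\}}+\mathbf 1_{\{h-j\}}\big),\qquad Q_L(t)=|\hat\varphi_L(\theta)|^2=\tfrac12(1+\cos h\theta)f_L(t).$$

The function $\varphi_L$ is nonnegative, is supported in $[-h,h]$, and takes values in $\frac12\mathbb Z$. It satisfies

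$$\sum_x\varphi_L(x)=L,\qquad\sum_x|x|\varphi_L(x)=Lh/2.\tag{8}$$

Inserting (7) into (4) gives

$$F(t)=A-t\,v(t)+G(t),\qquad G(t)=\sum_{L=1}^{h+1}b_LQ_L(t)+R(t).\tag{9}$$

Here $A$ is a constant, $v=\int v_a\,d\lambda$, $b_L=2\int\delta_h\beta_L\,d\lambda\ge0$, and

$$R(t)=(1+\cos h\theta)(1+\cos(h+1)\theta)\int\frac{\delta_h\delta_{h+1}}{a+t}\,d\lambda\ \ge0.$$

The integrals converge because, for fixed $h$, the quantities $\delta_h$, $w_h(n)$ with $n\ge1$, and $W_h(0)-1/(1+a)$ are $O((1+a)^{-2})$. The one exception is that $R(0)=\infty$ when $F(0)=\infty$.

Define the positive numbers

$$D=\int\delta_h\,d\lambda,\qquad\kappa=4\sum_{n=1}^{h-1}n\int w_h(n)\,d\lambda,\qquad B=\sum_LLb_L.$$

Then $\sum_Lb_L\le2D$. By (3), every state satisfies

$$\int\sum_it_i\,v(t_i)\,d\mu\le\kappa\rho.\tag{10}$$

Equality holds if and only if, almost surely, any $h-1$ consecutive collinear bonds contain at most one wall.

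**Lemma 2.** *We have $E_h=A-\kappa/h$ and $4J_h=\kappa+hB$.*

*Proof.* Consider stripes of width $h'\in\{h,h+1\}$ in direction $i$. Their spectral measure lies on the $i$-th axis, at points where $\cos h'\theta=-1$. So $R$ contributes nothing to the integral of (9), and (10) is an equality.

By (2), the integral of $Q_L$ is the mean square of $\sum_{j=0}^{L-1}\frac12(\sigma_{-je_i}+\sigma_{(h-j)e_i})$. For $h'=h$ every summand vanishes. For $h'=h+1$, the $j$-th summand is $\pm1$ if $-j$ is the first site of a constant run, and $0$ otherwise. At most one $j$ has this property, and one does with probability $L/(h+1)$. Hence

$$E_h=A-\frac\kappa h,\qquad E_{h+1}=A-\frac{\kappa}{h+1}+\frac B{h+1}.$$

The formula for $J_h$ follows. ∎

## 4. The surplus away from the axes

**Lemma 3.**

(i) *If $0\le t\le\tau\le16/h^2$, then $v(t)-v(\tau)\ge cDh^6(\tau-t)$.*

(ii) *If $0\le t\le\tau\le2$ and $\tau\ge11/h^2$, then $v(t)+F'(\tau)\ge cDh^4/(1+h^2t)$.*

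*Proof.* (i) Let $2\le n\le h-1$. Since $\sin(\pi/n)\ge3/(n+1)$, the smallest root of $f_n$ satisfies $18/h^2\le x_{n,1}\le20/n^2$. We have $1-x\ge e^{-3x}$ on $[0,8/9]$. So on $[0,16/h^2]$ formula (6) gives $f_n\ge e^{-8}n^2$, and then

$$-f_n'(t)=f_n(t)\sum_j\frac1{x_{n,j}-t}\ge\frac{f_n(t)}{x_{n,1}}\ge cn^4.$$

Also $f_1=1$ and $w_h(n)\ge\delta_h(h-n)$. Therefore

$$-v_a'(t)\ge c\,\delta_h\sum_{n=2}^{h-1}(h-n)n^4\ge c\,\delta_hh^6.$$

Integrate in $t$ and against $\lambda$.

(ii) Put $q_h=(h^2-1)/6\ge h^2/8$. We claim that

$$f_h(-a)\ge h^2(1+q_ha),\qquad f_h(t)\le\frac{h^2}{1+q_ht}\quad(0\le t\le2).$$

The first bound follows from (6). For $t\le x_{h,1}$, (6) gives $f_h(t)\le h^2e^{-q_ht}$, which implies the second. For $t\ge x_{h,1}\ge8/h^2$, use $f_h(t)\le2/t$ to get $(1+q_ht)f_h(t)\le h^2/4+h^2/3<h^2$.

Since $af_h(-a)=\cosh mh-1$, we have

$$W_h(0)=\delta_hf_h(-a)=\frac1{a+2/f_h(-a)},\qquad v_a(t)=\frac{W_h(0)}{a+t}\Big(1-\frac{f_h(t)}{f_h(-a)}\Big).$$

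The claim gives $f_h(t)/f_h(-a)\le1/(1+q_h(a+t))$. Hence

$$v_a(t)\ge\frac1{(a+2/h^2)(a+t+8/h^2)}.$$

Write $\alpha=h^2a$, $s=h^2t$ and $s'=h^2\tau\ge11$. Then $(\alpha+2)(\alpha+s+8)\le(\alpha+10)(\alpha+s')$. It follows that

$$h^{-4}\Big(v_a(t)-\frac1{(a+\tau)^2}\Big)\ge\frac{1-\frac{\alpha+10}{\alpha+s'}}{(\alpha+2)(\alpha+s+8)}\ge\frac1{(\alpha+11)^3(1+s)}.$$

Keeping the factors $j=1$ and $j=h-1$ in (6) gives

$$1/\delta_h=2+af_h(-a)\ge2+\alpha(1+\alpha/20)^2\ge c(\alpha+11)^3.$$

Thus $v_a(t)-(a+\tau)^{-2}\ge c\,\delta_hh^4/(1+s)$. Integrate, using $F'(\tau)=-\int(a+\tau)^{-2}d\lambda$. ∎

We measure distance from the axes by

$$u_i=\min(1,h^2t_i),\qquad\psi(k)=\sum_{i<j}u_iu_j,\qquad\Psi=\int\psi\,d\mu.$$

Fix once and for all a smooth function $\zeta:[0,\infty)\to[0,16)$ with $\zeta(s)=s$ on $[0,12]$ and $0<\zeta'\le1$. Put

$$\tau_k=h^{-2}\zeta(h^2T)\in[0,16/9),\qquad U(k)=\hat K(k)-A+\sum_it_i\,v(t_i).$$

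**Lemma 4.**

(a) *If $t_{\max}\ge11/h^2$, then $U(k)\ge G(t_{\max})+cDh^2\psi(k)$.*

(b) *If $t_{\max}\le12/h^2$, then $U(k)\ge G(\tau_k)+cDh^2\psi(k)$.*

*Proof.* At $k=0$, (b) is an equality by (9). Let $k\ne0$. By (5) and (9), for every $\tau\in(0,2]$,

$$U(k)-G(\tau)\ge\sum_it_i\,v(t_i)-\tau v(\tau)+F'(\tau)(T-\tau).\tag{11}$$

(a) Say $t_1=t_{\max}$, and take $\tau=t_1$. By Lemma 3(ii), the right side of (11) is

$$\sum_{i\ge2}t_i\big(v(t_i)+F'(t_1)\big)\ge cDh^2\sum_{i\ge2}u_i .$$

This suffices, since $\psi\le d\sum_{i\ge2}u_i$.

(b) Take $\tau=\tau_k\le T$. The right side of (11) equals

$$\sum_it_i\big(v(t_i)-v(\tau)\big)+(T-\tau)\big(v(\tau)+F'(\tau)\big).$$

Either $\tau=T$ or $\tau\ge12/h^2$, so the last term is nonnegative by Lemma 3(ii).

We have $t_i=h^{-2}\zeta(h^2t_i)$, and $\zeta'\ge c$ on $[0,12d]$. Hence $\tau-t_i\ge c(T-t_i)$. By Lemma 3(i), the sum is at least $cDh^6\sum_it_i(T-t_i)\ge cDh^2\psi$. ∎

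## 5. Integrality

For $g:\mathbb Z^d\to\mathbb C$ put

$$\|g\|=\sum_z|g(z)|(1+|z|/h)^4 .$$

This norm is submultiplicative under convolution. Say that $g$ **lifts** $\varphi_L$ if $\|g\|<\infty$ and $\hat g(\theta e_i)=\hat\varphi_L(\theta)$ for all $i$ and $\theta$. The last condition says that $\sum_{z:\,z_i=x}g(z)=\varphi_L(x)$ for all $i$ and $x$.

**Lemma 5.** *If $g$ lifts $\varphi_L$, then every state satisfies*

$$\int|\hat g|^2d\mu\ge L(1-h\rho)-C\|g\|\Psi.$$

*Proof.* For $z\in\mathbb Z^d$ consider the integer

$$\Delta_z=\sigma_z-\sigma_0-\sum_i(\sigma_{z_ie_i}-\sigma_0).$$

Its Fourier multiplier is $\sum_{|I|\ge2}\prod_{j\in I}(e^{ik_jz_j}-1)$, where $I$ ranges over subsets of $\{1,\dots,d\}$. Each factor satisfies

$$|e^{ik_jz_j}-1|^2\le\min(4,2z_j^2t_j)\le4(1+|z|/h)^2u_j.$$

Use this for two factors in each product, and bound the other factors by $2$ in modulus. Integrality and (2) give

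$$\langle|\Delta_z|\rangle\le\langle\Delta_z^2\rangle\le C(1+|z|/h)^4\Psi.\tag{12}$$

Now put

$$X=\sum_zg(z)\sigma_z,\qquad N=L\sigma_0+\sum_i\sum_x\varphi_L(x)(\sigma_{xe_i}-\sigma_0).$$

Since $g$ lifts $\varphi_L$, we have $X-N=\sum_zg(z)\Delta_z$. So $\langle|X-N|\rangle\le C\|g\|\Psi$ by (12).

Differences of spins are even and $\varphi_L$ takes values in $\frac12\mathbb Z$, so $N$ is an integer. It follows that

$$|X|^2\ge|N|-2|X-N|.$$

Indeed, this is trivial if $N=0$. If $|N|\ge1$, use $|X|^2\ge2|X|-1\ge2|N|-1-2|X-N|$.

Finally, by (3) and (8),

$$\langle|N|\rangle\ge\langle\sigma_0N\rangle\ge L-2\rho\sum_x|x|\varphi_L(x)=L(1-h\rho).$$

Taking expectations and using (2) proves the lemma. ∎

We now choose a lift adapted to Lemma 4. Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,11]$ and to $0$ on $[12,\infty)$. Put $\eta(k)=\prod_i\chi(h^2t_i)$. Lemma 4(a) applies wherever $\eta<1$, and Lemma 4(b) applies wherever $\eta>0$.

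**Lemma 6.** *For $1\le L\le h+1$ there is a lift $g_L$ of $\varphi_L$ with $\|g_L\|\le Ch$ and*

$$|\hat g_L(k)|^2\le\eta(k)\,Q_L(\tau_k)+(1-\eta(k))\,Q_L(t_{\max}).$$

*Proof.* The function $\varphi_L$ is symmetric about $y_0=(h-L+1)/2$, and $|x-y_0|\le h$ on its support. Thus $\hat\varphi_L(\theta)=e^{iy_0\theta}\Phi(\theta)$, where

$$\Phi(\theta)=\sum_x\varphi_L(x)\cos\big((x-y_0)\theta\big).$$

Let $\omega=\arccos(1-\tau_k)$, and define on $(-\pi,\pi]^d$

$$\hat g_L(k)=\eta(k)\,e^{iy_0(k_1+\dots+k_d)}\,\Phi(\omega)+(1-\eta(k))\,L^{1-d}\prod_j\hat\varphi_L(k_j).\tag{13}$$

If $k=\theta e_i$ and $\eta(k)>0$, then $\omega=|\theta|$. Since also $\hat\varphi_L(0)=L$, we get $\hat g_L(\theta e_i)=\hat\varphi_L(\theta)$ for all $\theta$.

The pointwise bound follows from convexity of $|\cdot|^2$, the identity $\Phi(\omega)^2=Q_L(\tau_k)$, and the bound $|\hat\varphi_L|\le L$.

It remains to bound the norm. In the variable $\xi=hk$, the function $\eta$ is supported in the fixed cube $|\xi_i|\le\pi\sqrt6$. This cube lies in the interior of the fundamental domain, because $h\ge3$. On it, each of the following functions has $\xi$-derivatives of every order bounded independently of $h$ and $L$:

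* $h^2t_i=h^2(1-\cos(\xi_i/h))$, and hence $\eta$ and $h^2\tau_k$;
* $h^2\omega^2$, because $\arccos^2(1-\tau)$ is analytic for $|\tau|<2$ and vanishes at $0$, while $\tau_k\le16/9$;
* $\cos(y\omega)=\cos\sqrt{(y/h)^2h^2\omega^2}$, uniformly for $|y|\le h$, because $\cos\sqrt{\,\cdot\,}$ is entire;
* $e^{iy_0(k_1+\dots+k_d)}$.

Integration by parts now shows that the Fourier coefficients of $\eta$, and those of $L^{-1}$ times the first term of (13), are at most $Ch^{-d}(1+|z|/h)^{-d-5}$ in modulus. Both sequences therefore have norm at most $C$.

The coefficients of $L^{1-d}\prod_j\hat\varphi_L(k_j)$ are nonnegative, have sum $L$, and are supported in $[-h,h]^d$. Their norm is at most $CL$. Submultiplicativity gives $\|g_L\|\le CL$, and $L\le2h$. ∎

## 6. Proofs of the theorems

**Proposition 7.** *There is an integer $h_0=h_0(d)\ge3$ with the following property. Let $h\ge3$, let $0\le\varepsilon\le\min(1,h/h_0)$, and put $J=(\kappa+\varepsilon hB)/4$. Then every state satisfies*

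$$\mathcal E_J(P)\ge\mathcal E_J(h)+cDh^2\Psi.\tag{14}$$

*If $\mathcal E_J(P)=\mathcal E_J(h)$, then $P$ is concentrated on $h$-stripes and $(h+1)$-stripes.*

*Proof.* Put $\tilde R(k)=\eta R(\tau_k)+(1-\eta)R(t_{\max})\ge0$, with $\tilde R(0)=R(0)$. Average the two parts of Lemma 4 with weights $1-\eta$ and $\eta$. By Lemma 6 and $\varepsilon\le1$,

$$U(k)\ge\varepsilon\sum_Lb_L|\hat g_L(k)|^2+\tilde R(k)+c_1Dh^2\psi(k).$$

Integrate against $\mu$. Using (10), Lemma 5, $\|g_L\|\le Ch$ and $\sum_Lb_L\le2D$, we obtain

$$E(P)\ge A-\kappa\rho+\varepsilon B(1-h\rho)+\int\tilde R\,d\mu+Dh\,(c_1h-C_1\varepsilon)\,\Psi.$$

The constants $c_1,C_1$ depend only on $d$. Choose $h_0\ge\max(3,2C_1/c_1)$, so that $C_1\varepsilon\le c_1h/2$. By Lemma 2, $2\mathcal E_J(h)=A+\varepsilon B$. Adding $4J\rho$ to both sides gives

$$2\mathcal E_J(P)\ge2\mathcal E_J(h)+\int\tilde R\,d\mu+\tfrac12c_1Dh^2\Psi,$$

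which proves (14).

Now suppose that $\mathcal E_J(P)=\mathcal E_J(h)$. Then $\Psi=0$, $\int\tilde R\,d\mu=0$, and (10) is an equality. The statements about $\sigma$ below hold almost surely.

By (12), $\Delta_z=0$ for all $z$. If $\sigma_{xe_i}=\sigma_{ye_j}=-\sigma_0$ with $i\ne j$, this would give $\sigma_{xe_i+ye_j}=-3\sigma_0$, which is impossible. So $\sigma$ is nonconstant on at most one axis. The identities $\Delta_z=0$ then show that $\sigma_z=s(z_i)$ for some $i$ and some $s:\mathbb Z\to\{\pm1\}$. By equality in (10), every maximal constant run of $s$ has length at least $h-1$.

Since $\Psi=0$, the measure $\mu$ is carried by the axes, where $\tilde R=R(t_{\max})$. Hence, with $\theta=k_1+\dots+k_d$,

$$(1+e^{ih\theta})(1+e^{i(h+1)\theta})=0\qquad\mu\text{-almost everywhere}.$$

By (2), the sequence $r(x)=s(x)+s(x+h)$ satisfies $r(x+h+1)=-r(x)$. There are two cases.

* If $r\equiv0$, choose $x$ with $s(x-1)\ne s(x)$, and put $h'=h$.
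* Otherwise choose $x$ with $r(x)\ne0$, and put $h'=h+1$.

In both cases, for every $j\in\mathbb Z$, the sequence $s$ takes the value $(-1)^js(x)$ at both ends of the interval $[x+jh',\,x+(j+1)h'-1]$. Each such interval is therefore a union of an odd number of maximal runs. Since $3(h-1)>h+1$, it is a single run. So $\sigma$ is an $h'$-stripe. ∎

### Proof of Theorem 2

For $h\in\{1,2\}$ we have $E_h=F(2/h)$. Integrating (5) with $\tau=2/h$ gives

$$E(P)\ge E_h+2F'(2/h)\,(\rho-1/h).$$

Since $F'<0$, this proves the claim.

Let $h\ge3$ and $0\le\varepsilon<\min(1,h/h_0)$. Then $J=(\kappa+\varepsilon hB)/4<J_h$, so $\mathcal E_J(h+1)>\mathcal E_J(h)$ by (1). By Proposition 7, the ground states are exactly the states concentrated on $h$-stripes. These values of $J$ fill an interval of positive length, because $B>0$.

The case $\varepsilon=0$ reads $E(P)\ge E_h+\kappa(1/h-\rho)$, with equality only for those states. This gives the remaining assertions. ∎

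### Proof of Theorem 1

**Part (c).** For $h\ge h_0$ we may take $\varepsilon=1$ in Proposition 7. Then $J=J_h$ by Lemma 2, and both widths attain the bound by (1).

**Monotonicity in (a).** Part (c) gives $\mathcal E_{J_h}(h+2)>\mathcal E_{J_h}(h+1)$. By (1), this says that $J_{h+1}>J_h$.

**Part (b).** Let $P$ have finite energy. The function $J\mapsto\mathcal E_J(P)-\mathcal E_J(h)$ is affine. By (c) it is nonnegative at $J_{h-1}$ and at $J_h$, and hence in between. If it vanishes at an interior point, it vanishes at both ends. Then (c), applied at both ends, forces $P$ to be concentrated on $h$-stripes.

**Part (d).** Let $\sigma'$ differ from an $h$-stripe $\sigma$ on a nonempty finite set. The difference $H(\sigma')-H(\sigma)$ is an absolutely convergent sum and is affine in $J$. So it suffices to treat $J=J_{h-1}$ and $J=J_h$.

Repeat the modification with a large period $n\in2h\mathbb Z$ in every direction, and let $P_n$ be the resulting state. Since $K$ is summable,

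$$n^d\big(\mathcal E_J(P_n)-\mathcal E_J(h)\big)\longrightarrow H(\sigma')-H(\sigma).$$

Let $\nabla_i$ denote the forward difference in direction $i$. The function $\nabla_1\nabla_2\sigma'=\nabla_1\nabla_2(\sigma'-\sigma)$ is not identically zero, because $\sigma'-\sigma$ is nonzero and finitely supported. So $\langle\Delta_{e_1+e_2}^2\rangle\ge n^{-d}$ under $P_n$.

By (12), $n^d\Psi\ge c$, whether $\Psi$ is defined with $h$ or with $h-1$. Now (14), with $\varepsilon=1$ and width $h$ or $h-1$, shows that the limit is strictly positive.

**The limit in (a).** Consider $h$-stripes in direction $1$. The integral

$$\int t_1e^{ink_1}d\mu=\tfrac12\big\langle(\nabla_1\sigma)_0(\nabla_1\sigma)_{ne_1}\big\rangle$$

equals $(2/h)(-1)^{n/h}$ if $h$ divides $n$, and $0$ otherwise. For $a>0$ we have

$$\frac1{a+t}=\frac1{\sinh m}\sum_{n\in\mathbb Z}e^{-m|n|}e^{in\theta}.\tag{15}$$

Summing a geometric series gives

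$$\int\frac{d\mu}{a+t_1}=\frac1a\Big(1-\int\frac{t_1\,d\mu}{a+t_1}\Big)=\frac1a\Big(1-\frac{2\tanh(mh/2)}{h\sinh m}\Big).$$

Hence, by (4),

$$J_h=\int\frac{(h+1)\tanh(mh/2)-h\tanh(m(h+1)/2)}{2a\sinh m}\,d\lambda(a).$$

The integrand is nonnegative, by the computation of Lemma 2 with $\lambda$ a point mass. It is at most $1/(2a\sinh m)$ and tends to this value as $h\to\infty$. At $a=0$ it equals $h(h+1)(2h+1)/24$, which tends to $\infty$. Fatou's lemma and the upper bound give

$$\lim_{h\to\infty}J_h=\int\frac{d\lambda(a)}{2a\sinh m}.$$

If $K$ is summable, comparing Fourier coefficients in (4) and (15) gives

$$\sum_{z:\,z_1=n}K(z)=\int\frac{e^{-mn}}{\sinh m}\,d\lambda\qquad(n\ge1).$$

Since $\sum_{n\ge1}ne^{-mn}=1/(2a)$, the limit equals $J_c$.

If $K$ is not summable, then $J_c=\infty$ by symmetry. Also $F(0)=\infty$, which forces $\int_{[0,1]}a^{-1}d\lambda=\infty$. So the limit is infinite as well. ∎

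**Remark.** Proposition 7 uses only properties (4) and (5) of the symbol. The lattice Coulomb and Yukawa symbols $\hat K=1/(a+T)$, with $a\ge0$, have both properties by convexity. So Theorem 2 and parts (b) and (c) of Theorem 1 hold for them too, in every dimension $d\ge2$ and with the same $h_0$.

## References

1. L. Bétermin and H. Knüpfer, *On Born's conjecture about optimal distribution of charges for an infinite ionic crystal*, J. Nonlinear Sci. 28 (2018).
2. N. Bouman, J. Draisma and J. van Leeuwaarden, *Energy minimisation of repelling particles on a toric grid*, arXiv:1203.0408.
3. H. Cohn and A. Kumar, *Universally optimal distribution of points on spheres*, J. Amer. Math. Soc. 20 (2007).
4. S. Daneri and E. Runa, *Exact periodic stripes for minimizers of a local/nonlocal interaction functional in general dimension*, Arch. Ration. Mech. Anal. 231 (2019); arXiv:1702.07334.
5. M. Deza and M. Laurent, *Geometry of Cuts and Metrics*, Springer, 1997.
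6. D. Fermi and A. Giuliani, *Periodic striped states in Ising models with dipolar interactions*, in The Physics and Mathematics of Elliott Lieb, EMS Press, 2022; arXiv:2203.01249.
7. J. Fröhlich, R. Israel, E. H. Lieb and B. Simon, *Phase transitions and reflection positivity II*, J. Stat. Phys. 22 (1980).
8. A. Giuliani, J. L. Lebowitz and E. H. Lieb, *Ising models with long-range dipolar and short-range ferromagnetic interactions*, Phys. Rev. B 74 (2006); arXiv:cond-mat/0604668.
9. A. Giuliani, J. L. Lebowitz and E. H. Lieb, *Striped phases in two dimensional dipole systems*, Phys. Rev. B 76 (2007); arXiv:0707.3760.
10. A. Giuliani, E. H. Lieb and R. Seiringer, *Formation of stripes and slabs near the ferromagnetic transition*, Comm. Math. Phys. 331 (2014), 333–350.
11. A. Giuliani and R. Seiringer, *Periodic striped ground states in Ising models with competing interactions*, Comm. Math. Phys. 347 (2016), 983–1007.
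12. A. Kerschbaum, *Striped patterns for generalized antiferromagnetic functionals with power law kernels of exponent smaller than $d+2$*, Nonlinear Anal. (2022).
13. A. B. MacIsaac, J. P. Whitehead, M. C. Robinson and K. De'Bell, *Striped phases in two-dimensional dipolar ferromagnets*, Phys. Rev. B 51 (1995).
14. D. Reggiani, *Global minimality of lamellae for isotropic Ohta–Kawasaki and Yukawa energies*, arXiv:2610.08485.
15. T. Zhang, *Universal optimality on finite Lee tori*, arXiv:2611.16377.
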